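\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\BE}{\mathbf{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

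\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cyclicity for abelian varieties over finite fields]{Hecke points, geometric sieve, and cyclicity for abelian varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $g\geq 1$ and let $A$ be a random principally polarised abelian variety of dimension $g$ over $\F_q$, with $q\to\infty$. We prove a geometric sieve for the action of Frobenius on the torsion of $A$, and deduce the following.
\begin{enumerate}
\item The probability that $A(\F_q)$ is cyclic is asymptotic to the product of the local densities. This extends Vl\u{a}du\c{t}'s theorem on elliptic curves to every dimension, and proves the cyclicity conjecture of Castryck, Folsom, Hubrechts and Sutherland for Jacobians of genus two.
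\item The same holds for the probability that $\End(A)$ is generated by Frobenius and Verschiebung.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q$ be a power of a prime $p$, and let $A$ be an abelian variety of dimension $g$ over $\F_q$. The group $A(\F_q)$ can be generated by $2g$ elements. How often is one enough? The question arises in cryptography, and for Jacobians it belongs to the Cohen--Lenstra heuristics for function fields.

Let $\CA_g(q)$ be the set of isomorphism classes of principally polarised abelian varieties of dimension $g$ over $\F_q$. We give it the probability measure $\BP_q$ proportional to $1/\#\Aut(A)$, where automorphisms respect the polarisation. (The uniform measure leads to the same results; see Remark \ref{rem:uniform}.) For a prime $\ell$, let $\sigma_\ell(A)$ be the Frobenius automorphism of $A[\ell](\overline{\F}_q)$. Up to conjugacy it is an element of
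\[
X_\ell(q):=\begin{cases}\{\sigma\in\GSp_{2g}(\F_\ell):\sigma\text{ has multiplier }q\},&\ell\neq p,\\ \GL_g(\F_p),&\ell=p,\end{cases}
\]
provided in the second case that $A$ is ordinary. The group $A(\F_q)$ is cyclic exactly when $\dim\ker(\sigma_\ell(A)-1)\leq 1$ for all $\ell$. One therefore expects this to happen with probability close to
\[
c_g(q):=\prod_\ell\frac{\#\{\sigma\in X_\ell(q):\dim\ker(\sigma-1)\leq 1\}}{\#X_\ell(q)}.
\]

For $g=1$ this is a theorem of Vl\u{a}du\c{t} \cite[Theorem 6.1]{Vla}. In that case the Weil pairing shows that only the divisors of $q-1$ can obstruct cyclicity. For $g\geq2$ there is no such restriction. The distribution of $\sigma_\ell(A)$ for fixed $\ell$ is well understood through monodromy (see Katz--Sarnak \cite{KS} and Achter--Holden \cite{AH}), but this method stops at a small power of $q$, while the obvious bound for an obstructing prime is about $q^{g/2}$. Castryck, Folsom, Hubrechts and Sutherland \cite[\S1.6]{CFHS} conjectured the formula for Jacobians of genus two over prime fields. Our first result proves it for abelian varieties of any dimension over arbitrary finite fields.

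\begin{theorem}\label{thm:cyclic}
Fix $g\geq1$. As $q\to\infty$ through prime powers,
\[
\BP_q\bigl(A(\F_q)\text{ is cyclic}\bigr)=c_g(q)+o(1).
\]
The constants $c_g(q)$ are bounded away from zero.
\end{theorem}

To the best of our knowledge this was not known for any $g\geq2$. Much is known about individual isogeny classes. Rybakov \cite{Ryb} described the groups that occur in a class with commutative endomorphism algebra. Giangreco-Maidana \cite{GM} and Marseglia--Springer \cite{MS} studied the classes all of whose members are cyclic. Achter--Altu\u{g}--Garcia--Gordon \cite{AAGG} gave a product formula for the size of a class, which is applied in \cite{MYAG} to the distribution of the trace of Frobenius. We do not use these results.

\begin{theorem}\label{thm:curves}
Choose a curve $C$ of genus $g$ over $\F_q$ with probability proportional to $1/\#\Aut(C)$.
\begin{enumerate}
\item If $g=2$ and $q\to\infty$, then $(\Jac C)(\F_q)$ is cyclic with probability $c_2(q)+o(1)$, and
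\[
c_2(q)=\prod_{\ell\nmid q-1}\left(1-\frac1{\ell(\ell-1)(\ell^2-1)}\right)\prod_{\ell\mid q-1}\left(1-\frac{\ell^5-\ell-1}{\ell^2(\ell^2-1)(\ell^4-1)}\right).
\]
For odd $q$ the same holds for $C:y^2=f(x)$ with $f$ a uniformly random square-free sextic. If $f$ is a uniformly random monic square-free quintic, it holds after the factor $151/180$ at $\ell=2$ is replaced by $37/60$.
\item If $g=3$ and $p\to\infty$, then $(\Jac C)(\F_q)$ is cyclic with probability $c_3(q)+o(1)$.
\end{enumerate}
\end{theorem}

For $q=p$, part (1) is the conjecture of \cite[\S1.6]{CFHS}, in both of its forms.

A square matrix is \emph{derogatory} if it has an eigenspace of dimension at least two over the algebraic closure. Let $c'_g(q)$ be the product over all primes $\ell$ of the proportion of non-derogatory elements in $X_\ell(q)$. Write $\pi$ for the Frobenius endomorphism of $A$.

\begin{theorem}\label{thm:end}
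Fix $g\geq1$. As $q\to\infty$,
\[
\BP_q\bigl(\End_{\F_q}(A)=\Z[\pi,q/\pi]\bigr)=c'_g(q)+o(1),
\]
and the constants $c'_g(q)$ are bounded away from zero.
\end{theorem}

All three theorems rest on the following analogue of Ekedahl's geometric sieve \cite{Eke}, in which the integral points of a box are replaced by the Frobenius elements of abelian varieties.

\begin{theorem}\label{thm:sieve}
Let $Z$ be a closed subscheme of $\GSp_{2g}$ over $\Z$. Assume that
\begin{itemize}
\item $Z(\F_\ell)$ is stable under conjugation by $\GSp_{2g}(\F_\ell)$ for every $\ell$;
\item $Z_{\overline\Q}$ meets each fibre of the multiplier in codimension at least two in that fibre.
\end{itemize}
Then for all $M\geq1$,
\[
\limsup_{q\to\infty}\ \BP_q\bigl(\sigma_\ell(A)\in Z(\F_\ell)\text{ for some prime }\ell>M,\ \ell\neq p\bigr)\ll_Z\frac1M.
\]
\end{theorem}

We obtain no rate of convergence in $q$. We also prove nothing about Jacobians of genus $g\geq4$ or hyperelliptic Jacobians of genus three, as these form a vanishing proportion of $\CA_g(q)$.

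\subsection*{Method of proof and plan of the article}
The primes $\ell\leq q^\delta$ are handled by Deligne's estimates (\S\ref{se:counting}). For the others we replace abelian varieties by integral symplectic similitudes $F$ of multiplier $q$, using the description of ordinary abelian varieties due to Deligne and Howe. The normalised matrices $F/\sqrt q$ are Hecke points, so they equidistribute in $\Sp_{2g}(\R)$. A volume computation (Appendix \ref{se:volume}) shows that the matrices with entries $O(\sqrt q)$ already account for almost all of $\CA_g(q)$. This is carried out in \S\ref{se:model}. For $g=1$ it is the classical link, due to Deuring and Eichler, between elliptic curves over $\F_q$ and fixed points of Hecke correspondences.

The sieve for these matrices is proved in \S\ref{se:sieve}. We use a pigeonhole argument of Cao--Huang \cite[\S4]{CH} and Cao--Huang--Zhang \cite[\S4]{CHZ}: if the bad primes of many translates of a point all divide one integer with few prime factors, and each prime spoils few translates, then some translate is good. In those papers the translates lie in an orbit of a torus, and the integer is the value of an invariant function. Here we need most translates to be good, and they must stay in a bounded region. We take $K$ two-sided translates $s_jFt_j$, with $s_j$ chosen by reduction theory, and use mixing to put them in general position. The integer is the value of an auxiliary polynomial of degree $O(\sqrt K)$. It comes from a dimension count of the kind used for bounding greatest common divisors, as in \cite{GFP}. The main theorems are deduced in \S\ref{se:proofs}.

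\subsection*{Notation}
The dimension $g$ is fixed, and implied constants may depend on it. We put
\[
G=\Sp_{2g},\quad H=\GSp_{2g},\quad \Gamma=G(\Z),\quad n=\dim G,\quad d=g(g+1)/2,
\]
and write $\omega$ for the standard symplectic form. The fibre of the multiplier $H\to\mathbb{G}_m$ over $u$ is $G^{(u)}$. The reduction map $\Gamma\to G(\Z/N)$ is surjective, with kernel $\Gamma(N)$. The Haar measure $\mu$ on $G(\R)$ gives $\Gamma$ covolume one. For a function $w$ on a finite set, $\overline w$ is its mean. A \emph{class function} on $X_\ell(q)$ is one invariant under conjugation by $H(\F_\ell)$, or by $\GL_g(\F_p)$ if $\ell=p$. Expectation for $\BP_q$ is written $\BE_q$.

Limits are taken along a sequence of prime powers $q\to\infty$. By passing to subsequences, we may and do assume that along this sequence \emph{either $p$ is constant or $p\to\infty$}.

\section{Counting with congruence conditions}\label{se:counting}

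This section collects two counting results, one for abelian varieties and one for integral matrices, together with some facts on matrices over finite fields.

\subsection{Frobenius classes to small moduli}
For $N$ prime to $q$, the action of Frobenius on $A[N]$ defines $\sigma_N(A)\in G^{(q)}(\Z/N)$ up to conjugation by $H(\Z/N)$. The next statement is a standard form of the Chebotarev theorem (cf.\ \cite[Chapter 9]{KS}). We include the proof because we need uniformity in $N$ and $p$.

\begin{proposition}\label{prop:cheb}
Let $N$ be prime to $q$, and let $\CC\subset G^{(q)}(\Z/N)$ be stable under conjugation by $H(\Z/N)$. Then
\[
\sum_{\substack{A\in\CA_g(q)\\ \sigma_N(A)\in\CC}}\frac1{\#\Aut(A)}=q^d\left(\frac{\#\CC}{\#G(\Z/N)}+O\bigl(N^nq^{-1/2}\bigr)\right).
\]
In particular $\sum_{A\in\CA_g(q)}1/\#\Aut(A)\sim q^d$.
\end{proposition}

\begin{proof}
Choose $N_0\in\{3,4\}$ prime to $q$. Replacing $N$ by $N_0N$ and $\CC$ by its preimage, we may assume $N_0\mid N$. Let $S$ be the fine moduli scheme over $\Z[1/N,\zeta_N]$ of principally polarised abelian varieties with a symplectic level $N$ structure. By \cite[Chapter IV, \S\S5--6]{FC} it is smooth with geometrically connected fibres of dimension $d$, and it is the complement of a relative normal crossings divisor in a smooth proper algebraic space. So all its geometric fibres have the Betti numbers of $\Gamma(N)\backslash\mathbb H_g$, where $\mathbb H_g$ is the Siegel upper half-space. This manifold is a covering of degree $O(N^n)$ of $\Gamma(N_0)\backslash\mathbb H_g$, which has the homotopy type of a finite complex. The sum of the Betti numbers is therefore $O(N^n)$.

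Fix a primitive $N$-th root of unity $\zeta\in\overline\F_q$. An element $\sigma\in G^{(q)}(\Z/N)$ turns $(\Z/N)^{2g}$ into an \'etale group scheme over $\F_q$, with the pairing $\zeta^{\omega}$ into $\mu_N$. Principally polarised abelian varieties with a symplectic isomorphism from this group scheme to $A[N]$ are classified by an $\F_q$-form $S_\sigma$ of $S_{\overline\F_q}$. By the trace formula and Deligne's bounds \cite{Del80},
\[
\#S_\sigma(\F_q)=q^d+O(N^nq^{d-1/2}).
\]
Each $A$ has $\#G(\Z/N)$ symplectic bases of $A[N](\overline\F_q)$, and $\Aut(A)$ permutes them freely since $N\geq3$. Hence the sum in the statement equals $\#G(\Z/N)^{-1}\sum_{\sigma\in\CC}\#S_\sigma(\F_q)$.
\end{proof}

\begin{remark}\label{rem:curves}
For $g\geq2$, the moduli scheme of curves with a symplectic level $N\geq 3$ structure also has smooth geometrically connected fibres \cite[\S5]{DM}. For fixed $N$ their Betti numbers are bounded, by constructibility. The same proof thus gives Proposition \ref{prop:cheb} for Jacobians of curves $C$ weighted by $1/\#\Aut(C)$, with $3g-3$ in place of $d$ and with error term $O_N(q^{-1/2})$.
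\end{remark}

\subsection{Hecke points}
Put $a_q=\diag(1_g,q1_g)$ and $\CM_q=\Gamma a_q\Gamma$. For $F\in\CM_q$ and $\Omega\subset G(\R)$ we write
\[
x_F:=F/\sqrt q\in G(\R),\qquad \CM_q(\Omega):=\{F\in\CM_q:x_F\in\Omega\}.
\]
Taking the span of the rows modulo $q$ identifies $\Gamma\backslash\CM_q$ with the set of Lagrangian direct summands of $(\Z/q)^{2g}$. So
\begin{equation}\label{eq:degree}
h_q:=\#(\Gamma\backslash\CM_q)=q^d\prod_{i=1}^g(1+p^{-i})\asymp q^d.
\end{equation}
Let $\theta_{q,N}$ be the law of $\gamma_1a_q\gamma_2\bmod N$, for independent uniform $\gamma_1,\gamma_2\in G(\Z/N)$. Here $p$ may divide $N$. For square-free $N$ this law is the product of the $\theta_{q,\ell}$ over $\ell\mid N$. For $\ell\neq p$, the law $\theta_{q,\ell}$ is uniform on $X_\ell(q)$.

We use the following case of a theorem of Eskin--Oh \cite{EO}; see also Clozel--Oh--Ullmo \cite{COU}. Let $\Lambda\subset\Gamma$ have finite index, and let $b_i\in G(\R)$ be elements commensurating $\Lambda$ with $\#(\Lambda\backslash\Lambda b_i\Lambda)\to\infty$. Then the finite sets $\Lambda\backslash\Lambda b_i\Lambda$ equidistribute in $\Lambda\backslash G(\R)$ for the invariant probability measure.

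\begin{proposition}\label{prop:hecke}
Fix $N\geq1$ and a bounded set $\Omega\subset G(\R)$ with $\mu(\partial\Omega)=0$. Uniformly for functions $w$ from matrices modulo $N$ to $[0,1]$,
\[
\sum_{F\in\CM_q(\Omega)}w(F\bmod N)=h_q\left(\mu(\Omega)\int w\,\mathrm d\theta_{q,N}+o(1)\right).
\]
\end{proposition}

\begin{proof}
Let $\Lambda=\Gamma(N)$. As $\Lambda$ is normal in $\Gamma$, the group $G(\Z/N)^2$ permutes the double cosets $\Lambda b\Lambda\subset\CM_q$ transitively. Their number $k$ is thus bounded, and each consists of $[\Gamma:\Lambda]h_q/k$ cosets of $\Lambda$. The elements $x_b$ commensurate $\Lambda$, and $\Lambda$ has covolume $[\Gamma:\Lambda]$. By the theorem just quoted, each double coset contains $(\mu(\Omega)+o(1))h_q/k$ elements of $\CM_q(\Omega)$. Reduction modulo $N$ is constant on each double coset, and the reduction of a uniformly chosen double coset has law $\theta_{q,N}$.
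\end{proof}

\subsection{Similitudes over finite fields}
Let $Z_{\mathrm{der}}\subset H$ be the closed subscheme on which $1,F,\dots,F^{2g-1}$ are linearly dependent. Its points over a field are the derogatory similitudes. Part (3) below is familiar from work of Chavdarov \cite{Cha}.

\begin{lemma}\label{le:finite}
Let $\ell$ be a prime and $u\in\F_\ell^\times$.
\begin{enumerate}
\item The scheme $Z_{\mathrm{der}}$ satisfies the hypotheses of Theorem \ref{thm:sieve}. For any $Z$ satisfying them, the proportion of $G^{(u)}(\F_\ell)$ lying in $Z$ is $O_Z(\ell^{-2})$.
\item For each monic $h\in\F_\ell[y]$ of degree $g$, some non-derogatory element of $G^{(u)}(\F_\ell)$ has characteristic polynomial $x^gh(x+u/x)$.
\item There is $c=c(g)>0$ such that, for all large $\ell$, each of the following holds for a proportion at least $c$ of $G^{(u)}(\F_\ell)$: \emph{(a)} the characteristic polynomial is irreducible; \emph{(b)} it is the product of an irreducible quadratic and $2g-2$ distinct linear factors.
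\end{enumerate}
\end{lemma}

\begin{proof}
(1) Work over $\overline\Q$. By Witt's theorem, the $G$-orbit of a pair of independent vectors has dimension $4g-1$. So the elements of a fibre of the multiplier which act on a given plane by a given scalar form a set of dimension at most $n-(4g-1)$. The plane and the scalar depend on $(4g-4)+1$ parameters. Hence $Z_{\mathrm{der}}$ meets the fibre in dimension at most $n-2$.

For general $Z$, the set of points of $\mathbb G_{m,\Z}$ over which $Z$ has a fibre of dimension greater than $n-2$ is constructible and has no point of characteristic zero. It therefore lies over finitely many primes. For the other primes the fibres have dimension at most $n-2$ and bounded degree, so they have $O_Z(\ell^{n-2})$ points.

(2) Let $R=\F_\ell[y]/(h)$ and $V=R[x]/(x^2-yx+u)$, a free $R$-module of rank two. Since $y=x+u/x$, we have $V\cong\F_\ell[x]/(x^gh(x+u/x))$. The coefficient of $y^{g-1}$ in $\det_R(v,v')$ is a symplectic form on $V$. Multiplication by $x$ has $R$-determinant $u$, so it is the required element.

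(3) If $x^gh(x+u/x)$ is square-free, the centraliser in $G$ of the element in (2) is a torus of dimension $g$. Its conjugacy class then has density at least $(\ell+1)^{-g}$. It remains to find $\gg\ell^g$ polynomials of each shape. For (a), take the minimal polynomials of those $\alpha\in\F_{\ell^{2g}}$ with $\alpha^{\ell^g+1}=u$ that lie in no proper subfield. There are $\ell^g+O(\ell^{2g/3})$ such $\alpha$. For (b), take $h=\prod_i(y-b_i)$ with distinct $b_i\in\F_\ell$, where $b_1^2-4u$ is a non-square and the other $b_i^2-4u$ are non-zero squares.
\end{proof}

\section{The geometric sieve for Hecke points}\label{se:sieve}

\begin{definition}
A family of subsets $B_q\subset\CM_q$ is \emph{negligible} if $\#(B_q\cap\CM_q(\Omega))=o(q^d)$ for every bounded $\Omega\subset G(\R)$.
\end{definition}

In this section we prove the following estimates, which concern primes beyond the reach of Propositions \ref{prop:cheb} and \ref{prop:hecke}.

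\begin{theorem}\label{thm:matrixsieve}
The following families are negligible.
\begin{enumerate}
\item The sets $\{F\in\CM_q:f_q(F\bmod\ell_q)=0\}$. Here $\ell_q\to\infty$ are primes, possibly equal to $p$, and $f_q$ is a polynomial of bounded degree over $\F_{\ell_q}$ in the matrix entries which does not vanish on all of $\CM_q\bmod\ell_q$.
\item The sets
\[
\{F\in\CM_q:F\bmod\ell\in Z(\F_\ell)\text{ for some prime }\ell>q^\delta,\ \ell\neq p\}.
\]
Here $\delta>0$, and $Z\subset H$ is a closed subscheme with $Z_\Q$ of codimension at least two in $H_\Q$.
\end{enumerate}
\end{theorem}

\subsection{Translates in general position}
Fix $e\geq1$. Let $\CP$ be the space of functions on $G_\Q\times G_\Q$ given by polynomials of degree at most $e$ in the entries of each of the two matrices, and let $m=\dim\CP$. We say that a sequence $(s_j,t_j)_{1\leq j\leq K}$ in $\Gamma^2$ is in \emph{$e$-general position} if, for each set of at most $m$ indices $j$, the evaluations at the points $(s_j,t_j)$ are linearly independent forms on $\CP$.

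\begin{lemma}\label{le:modl}
Let $(s_j,t_j)_{j\leq K}$ be in $e$-general position, and let $\ell$ be a prime which is large in terms of this sequence. Let $f$ be a polynomial of degree at most $e$ over $\F_\ell$ which does not vanish on all of $\CM_q\bmod\ell$. Then for every $F\in\CM_q$, fewer than $m$ indices $j$ satisfy $f(s_jFt_j\bmod\ell)=0$.
\end{lemma}

\begin{proof}
Let $v(s,t)$ be the vector of all monomials of degree at most $e$ in the entries of each of $s$ and $t$. Since $\Gamma$ is Zariski dense in $G$, the vectors $v(s,t)$ with $(s,t)\in\Gamma^2$ generate a lattice $L$ of rank $m$. Any $m$ of the $v(s_j,t_j)$ generate a subgroup of finite index in $L$. Take $\ell$ prime to all these indices.

The map $(s,t)\mapsto f(sFt\bmod\ell)$ is a linear form in $v(s,t)\bmod\ell$. If it vanished at $m$ terms of the sequence, it would vanish on $L$. Then $f$ would vanish on the reduction of $\Gamma F\Gamma=\CM_q$.
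\end{proof}

By a \emph{fundamental domain} we mean a Borel set $\CD\subset G(\R)$ with $\mu(\partial\CD)=0$ which contains exactly one point of each coset $\Gamma x$. Any small open ball that injects into $\Gamma\backslash G(\R)$ lies in a fundamental domain. To see this, extend it to a sequence of such balls whose images form a locally finite cover, and remove from each ball the $\Gamma$-translates of the earlier ones.

Given $\CD$, define $s(x,t)\in\Gamma$, for $x\in\CD$ and $t\in\Gamma$, by the condition
\[
s(x,t)\,x\,t\in\CD .
\]

\begin{lemma}\label{le:position}
For all $K\geq0$ and $\ep>0$ there are $t_1,\dots,t_K\in\Gamma$ such that the sequence $(s(x,t_j),t_j)_{j\leq K}$ is in $e$-general position for all $x\in\CD$ outside a set of measure less than $\ep$.
\end{lemma}

\begin{proof}
We use induction on $K$, the case $K=0$ being empty. As $\Gamma$ is countable, we can choose $t_1,\dots,t_{K-1}$ so that, outside a set of measure less than $\ep/2$, the sequence $(s(x,t_j),t_j)_{j<K}$ is one of finitely many sequences in $e$-general position. For each of these sequences and each set of fewer than $m$ of its terms, pick a non-zero element of $\CP$ with integer coefficients that vanishes at those terms. Let $\Theta$ be the product of all the chosen elements. It is non-zero because $G\times G$ is irreducible. Appending a point where $\Theta\neq0$ to any of our finitely many sequences preserves $e$-general position. So it suffices to find $t\in\Gamma$ with
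\begin{equation}\label{eq:goal}
\mu\{x\in\CD:\Theta(s(x,t),t)=0\}<\ep/2.
\end{equation}

Pick $(s_0,t_0)\in\Gamma^2$ with $\Theta(s_0,t_0)\neq0$. For a prime $r$ not dividing this integer, $\Theta(\cdot,t_0)$ is a non-zero function of bounded degree on the geometrically irreducible variety $G_{\F_r}$. Its zero set $W\subset G(\F_r)$ thus has density $O_\Theta(1/r)$. Fix $r$ so that this density is less than $\ep/4$.

The space $\Gamma(r)\backslash G(\R)$ is tiled by the images of the sets $\gamma\CD$, for $\gamma\in\Gamma(r)\backslash\Gamma=G(\F_r)$. We have $s(x,t)\equiv\gamma\bmod r$ exactly when $xt\in\Gamma(r)\gamma^{-1}\CD$. By the Howe--Moore theorem \cite{HM}, right translation by $G(\R)$ is mixing on $\Gamma(r)\backslash G(\R)$. Hence for each $\gamma$,
\[
\mu\{x\in\CD:s(x,t)\equiv\gamma\bmod r\}\longrightarrow\frac1{\#G(\F_r)}\qquad(t\to\infty).
\]
Let $t\to\infty$ within $t_0\Gamma(r)$. For such $t$, the equation $\Theta(s(x,t),t)=0$ forces $s(x,t)\bmod r\in W$. So \eqref{eq:goal} holds for $t$ large.
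\end{proof}

\subsection{A criterion for negligibility}

\begin{lemma}\label{le:criterion}
Let $B_q\subset\CM_q$, let $e\geq1$, and let $\kappa(K)$ be a function with $\kappa(K)=o(K)$ as $K\to\infty$. Suppose that, for every $K$ and every sequence $(s_j,t_j)_{j\leq K}$ in $e$-general position, the sets
\[
\bigl\{F\in\CM_q:\#\{j:s_jFt_j\in B_q\}>\kappa(K)\bigr\}
\]
are negligible. Then the sets $B_q$ are negligible.
\end{lemma}

\begin{proof}
A bounded set is covered by finitely many fundamental domains. So it is enough to show that $\#(B_q\cap\CM_q(\CD))=o(h_q)$ for each fundamental domain $\CD$.

The set $\CM_q(\CD)$ is a system of representatives for $\Gamma\backslash\CM_q$. It has $h_q$ elements, and for $t\in\Gamma$ the map $F\mapsto s(x_F,t)Ft$ permutes it. Fix $K$ and $\ep$, and take $t_1,\dots,t_K$ from Lemma \ref{le:position}. Then
\begin{equation}\label{eq:average}
K\cdot\#(B_q\cap\CM_q(\CD))=\sum_{F\in\CM_q(\CD)}\#\{j:s(x_F,t_j)Ft_j\in B_q\}.
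\end{equation}

The level sets of $x\mapsto(s(x,t_j))_j$ have the form $\CD\cap\bigcap_js_j^{-1}\CD t_j^{-1}$, so their boundaries are null. Hence there is a bounded set $E\subset\CD$, with null boundary and $\mu(E)>1-\ep$, on which $(s(x,t_j),t_j)_j$ takes finitely many values, all in $e$-general position. By Proposition \ref{prop:hecke}, at most $(\ep+o(1))h_q$ terms of \eqref{eq:average} have $x_F\notin E$. By hypothesis, all but $o(h_q)$ of the other terms are at most $\kappa(K)$. Every term is at most $K$. Therefore
\[
\limsup_{q\to\infty}\frac{\#(B_q\cap\CM_q(\CD))}{h_q}\leq\frac{\kappa(K)}K+\ep,
\]
and the right side can be made arbitrarily small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:matrixsieve}}
Part (1) follows from Lemmas \ref{le:modl} and \ref{le:criterion}, with $e$ a bound for the degrees and $\kappa(K)=m$.

For part (2), call the sets in question $B_q$. Choose integral polynomials in the matrix entries that define $Z$ in $H$, and let $e$ bound their degrees. Fix a sequence $(s_j,t_j)_{j\leq K}$ in $e$-general position, and put $Z_j=s_j^{-1}Zt_j^{-1}\subset H$.

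\emph{Step 1: one prime spoils few translates.} We have $\dim H_\Q=n+1$ and $\dim Z_\Q\leq n-1$. So $\#Z(\F_\ell)\ll_Z\ell^{n-1}$, which is less than $\#G(\F_\ell)$ for large $\ell$. For such $\ell\neq p$, one of the defining polynomials of $Z$ does not vanish on all of $\CM_q\bmod\ell=G^{(q)}(\F_\ell)$. Let $q$ be large and $F\in\CM_q$. By Lemma \ref{le:modl}, for each prime $\ell>q^\delta$ other than $p$ there are fewer than $m$ indices $j$ with $F\bmod\ell\in Z_j(\F_\ell)$.

\emph{Step 2: an auxiliary polynomial.} Consider the rational polynomials of degree at most $D\geq 1$ in the matrix entries. Their image in $\Q[H]$ has dimension at least $C_1D^{n+1}$, and their image in $\Q[Z]$ has dimension at most $C_2D^{n-1}$. Here $C_1,C_2>0$ depend only on $g$ and $Z$. The second bound also holds for each $Z_j$, which is the image of $Z$ under a linear automorphism of the space of matrices. Take
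\[
D=\bigl\lfloor (C_2K/C_1)^{1/2}\bigr\rfloor+1,
\]
so that $C_1D^{n+1}>KC_2D^{n-1}$. Then some polynomial $\Psi$ of degree at most $D$ is non-zero in $\Q[H]$ and zero in every $\Q[Z_j]$. After multiplying by a positive integer, we may assume that $\Psi$ has integer coefficients and is zero in every $\Z[Z_j]$. Thus, for $F\in\CM_q$ and $\ell\neq p$,
\begin{equation}\label{eq:divides}
F\bmod\ell\in Z_j(\F_\ell)\text{ for some }j\quad\Longrightarrow\quad\ell\mid\Psi(F).
\end{equation}

\emph{Step 3: the zeros of $\Psi$ are negligible.} Let $\Psi_i$ be the homogeneous component of $\Psi$ of largest degree $i$ that is non-zero on $H_\Q$. As $\R_{>0}\cdot G(\R)$ is Zariski dense in $H$, the function $\Psi_i$ is not identically zero on the connected group $G(\R)$. Its zero set there is closed and null. For bounded $\Omega$ and $F\in\CM_q(\Omega)$ we have
\begin{equation}\label{eq:size}
\Psi(F)=q^{i/2}\bigl(\Psi_i(x_F)+O_{\Psi,\Omega}(q^{-1/2})\bigr).
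\end{equation}
So if $\Psi(F)=0$ and $q$ is large, then $x_F$ lies in any prescribed neighbourhood of the compact null set $\overline\Omega\cap\{\Psi_i=0\}$. By Proposition \ref{prop:hecke}, the sets $\{F\in\CM_q:\Psi(F)=0\}$ are negligible.

\emph{Step 4: conclusion.} Let $\Omega$ be bounded, $q$ large, and $F\in\CM_q(\Omega)$ with $\Psi(F)\neq0$. By \eqref{eq:size} we have $|\Psi(F)|\leq q^D$, so $\Psi(F)$ has at most $D/\delta$ prime factors greater than $q^\delta$. By \eqref{eq:divides} and Step 1,
\[
\#\{j:s_jFt_j\in B_q\}\leq mD/\delta=:\kappa(K).
\]
The function $\kappa(K)$ does not depend on the sequence $(s_j,t_j)$, and it is $O_{Z,\delta}(\sqrt K)$. By Step 3, Lemma \ref{le:criterion} applies. \qed

\section{A matrix model for random abelian varieties}\label{se:model}

We now show that $\BP_q$ is well approximated by counting matrices in a bounded region.

Every $F\in\CM_q$ has rank $g$ modulo $p$. We call $F$ \emph{ordinary} if $F\bmod p$ induces an automorphism of its image. Equivalently, exactly $g$ of its eigenvalues are $p$-adic units. We then write $\sigma_p(F)\in\GL_g(\F_p)$ for this automorphism, up to conjugacy. For $\ell\neq p$ we put $\sigma_\ell(F)=F\bmod\ell$. We call $F$ \emph{admissible} if it is ordinary, its characteristic polynomial is irreducible over $\Q$, and the Galois group of this polynomial contains a transposition. Let $\CM_q^*(\Omega)$ be the set of admissible elements of $\CM_q(\Omega)$.

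\begin{theorem}\label{thm:model}
Let $\ep>0$. There are a bounded set $\Omega\subset G(\R)$ with null boundary and $1-\ep\leq2^{-g-1}\mu(\Omega)\leq1$, and maps $\CM_q^*(\Omega)\to\CA_g(q)$, $F\mapsto A_F$, with the following properties.
\begin{enumerate}
\item Each $A_F$ is ordinary, with the same characteristic polynomial as $F$ and with $\Aut(A_F)=\{\pm1\}$. Moreover $\sigma_\ell(A_F)$ is conjugate to $\sigma_\ell(F)$ for every prime $\ell$.
\item For any functions $\varphi_q:\CA_g(q)\to[0,1]$,
\[
\limsup_{q\to\infty}\Bigl|\BE_q\varphi_q-\frac1{2^{g+1}q^d}\sum_{F\in\CM_q^*(\Omega)}\varphi_q(A_F)\Bigr|\leq\ep.
\]
\end{enumerate}
\end{theorem}

\subsection{Counting admissible matrices}

\begin{lemma}\label{le:admissible}
Fix a bounded set $\Omega$ with null boundary and a finite set $S$ of primes. Uniformly for class functions $w_\ell:X_\ell(q)\to[0,1]$,
\[
\sum_{F\in\CM_q^*(\Omega)}\prod_{\ell\in S}w_\ell(\sigma_\ell(F))=q^d\Bigl(\mu(\Omega)\prod_{\ell\in S}\overline{w_\ell}+o(1)\Bigr).
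\]
\end{lemma}

\begin{proof}
The conditions on the characteristic polynomial hold as soon as both shapes in Lemma \ref{le:finite}(3) occur among its reductions. Apply Proposition \ref{prop:hecke} with $N$ a product of $k+1$ large primes, at most one of which is $p$. It shows that these conditions fail for at most $(2(1-c)^k\mu(\Omega)+o(1))h_q$ elements of $\CM_q(\Omega)$. As $k$ is arbitrary, we may sum over all ordinary $F$ instead.

A matrix with law $\theta_{q,p}$ is conjugate to
\begin{equation}\label{eq:modp}
\diag(1_g,0)\,\gamma=\begin{pmatrix}a&b\\0&0\end{pmatrix},
\end{equation}
where $\gamma$ is uniform in $G(\F_p)$ and $(a\ b)$ is its upper half. It is ordinary exactly when $a$ is invertible, and then $\sigma_p=a$. By the decomposition of the big cell, each $a\in\GL_g(\F_p)$ occurs for $p^{2d}$ elements $\gamma$. Also $\#G(\F_p)=p^d\,\#\GL_g(\F_p)\prod_{i=1}^g(p^i+1)$. So by \eqref{eq:degree} the ordinary matrices have $\theta_{q,p}$-measure $q^d/h_q$, and conditionally on being ordinary, $a$ is uniform in $\GL_g(\F_p)$.

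If $p$ is constant, the lemma now follows from Proposition \ref{prop:hecke}, with $N$ the product of the primes in $S\cup\{p\}$.

If $p\to\infty$, then $h_q\sim q^d$ and eventually $p\notin S$. By \eqref{eq:modp}, $F$ fails to be ordinary exactly when $p$ divides the coefficient of $x^g$ in its characteristic polynomial. This does not happen for $F=a_q$. By Theorem \ref{thm:matrixsieve}(1) the non-ordinary matrices are negligible, and we conclude by Proposition \ref{prop:hecke} with $N=\prod_{\ell\in S}\ell$.
\end{proof}

\subsection{Deligne modules}\label{se:deligne}
Let $\CE\subset G(\R)$ be the set of elements with $2g$ distinct eigenvalues, all of absolute value one. None of these eigenvalues is real, because $\pm1$ can only occur with even multiplicity.

Let $F$ be a positive multiple of an element of $\CE$. A \emph{type} is a set $\Phi$ consisting of one eigenvalue of $F$ from each complex conjugate pair. It defines a complex structure $I_\Phi$ on $\R^{2g}$, acting by $i$ on the eigenlines for $\Phi$. These are all the complex structures commuting with $F$. The space $\R^{2g}$ is an orthogonal sum of $g$ symplectic planes stable under $F$, and on each plane exactly one of the two choices makes $\omega(v,I_\Phi v)$ positive definite. So there is a unique type $\Phi(F)$ for which $\omega(v,I_\Phi v)$ is positive definite on $\R^{2g}$. In other words, each $x\in\CE$ has a unique fixed point $\tau(x)$ in $\mathbb H_g$.

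We recall the theorems of Deligne \cite[\S7]{Del69} and Howe \cite[\S4]{How} in the case we need. Let $f\in\Z[x]$ be monic and irreducible of degree $2g$. Assume that its complex roots are non-real of absolute value $\sqrt q$, and that exactly $g$ of its $p$-adic roots are units. Let $\iota$ be an embedding into $\BC$ of an algebraic closure of the fraction field of the Witt ring $W(\overline\F_q)$. The images under $\iota$ of the non-unit roots of $f$ form a type $\Phi_\iota$. For an ordinary abelian variety $A$ over $\F_q$, let $T_\iota(A)$ be the first integral homology of its canonical lift, viewed over $\BC$ through $\iota$. It carries an action of Frobenius, and a polarisation gives it an alternating form. With a suitable sign convention for this form, the following hold.
\begin{itemize}
\item[(D1)] The functor $T_\iota$ induces a bijection from the set of $A\in\CA_g(q)$ with characteristic polynomial $f$ to the set of $\Gamma$-conjugacy classes of integral matrices $F$ with multiplier $q$, characteristic polynomial $f$ and $\Phi(F)=\Phi_\iota$. The group $\Aut(A)$ is the centraliser of $F$ in $\Gamma$, and $\End_{\F_q}(A)$ is the ring of integral matrices commuting with $F$.
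\item[(D2)] For $\ell\neq p$, the module $T_\iota(A)\otimes\Z_\ell$ is the Tate module of $A$, compatibly with Frobenius and, up to a unit, with the Weil pairing. Further, $T_\iota(A)\otimes\Z_p=T'\oplus T''$, where $F$ is invertible on $T'$ and $q/F$ is invertible on $T''$, and $T'=\varprojlim A[p^k](\overline\F_q)$.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:model}}
Let $\CS\subset\mathbb H_g$ be the interior of a Dirichlet domain for $\Gamma/\{\pm1\}$. Then $\gamma\CS\cap\CS=\varnothing$ for $\gamma\neq\pm1$, and $\Gamma\CS$ has full measure. Put
\[
\CR:=\{x\in\CE:\tau(x)\in\CS\}.
\]
By Proposition \ref{prop:volume}, the set $\CR$ is open and $\mu(\CR)=2^{g+1}$. Let $\Omega\subset\CR$ be a finite union of small balls with $\mu(\Omega)\geq2^{g+1}(1-\ep)$.

Let $F\in\CM_q^*(\Omega)$ have characteristic polynomial $f$. The Galois group of $f$ commutes with the fixed-point-free involution $\alpha\mapsto q/\alpha=\overline\alpha$ of the roots. Any transposition in it therefore exchanges some $\alpha$ with $\overline\alpha$. Since $f$ is irreducible, the group contains all $g$ such transpositions, so it permutes the $2^g$ types transitively. For $\rho\in\Aut(\BC)$ we have $\Phi_{\rho\circ\iota}=\rho(\Phi_\iota)$. Hence for each such $f$ and each type $\Phi$ we can fix an embedding $\iota(f,\Phi)$ whose type is $\Phi$. We define $A_F$ by applying (D1) with the embedding $\iota(f,\Phi(F))$.

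Suppose that $F'=\gamma F\gamma^{-1}$, with $F,F'\in\CM_q^*(\Omega)$ and $\gamma\in\Gamma$. Then $\tau(x_{F'})=\gamma\tau(x_F)$ and both points lie in $\CS$, so $\gamma=\pm1$. This shows that $\Aut(A_F)=\{\pm1\}$, which together with (D2) proves (1). It also shows that $F$ is determined by $A_F$ and $\Phi(F)$. So the fibres of $F\mapsto A_F$ have at most $2^g$ elements.

Let $\nu_q$ be the measure on $\CA_g(q)$ which gives $A$ the mass $2^{-g-1}q^{-d}\,\#\{F:A_F=A\}$. By the previous paragraph and Proposition \ref{prop:cheb},
\[
\nu_q(A)\leq\frac1{q^d\,\#\Aut(A)}=(1+o(1))\,\BP_q(A)
\]
uniformly in $A$. By Lemma \ref{le:admissible} with $S=\varnothing$, the total mass of $\nu_q$ is at least $1-\ep-o(1)$. Hence $\sum_A|\BP_q(A)-\nu_q(A)|\leq\ep+o(1)$, which is (2). \qed

\begin{remark}\label{rem:uniform}
Letting $\ep\to0$, we see that with probability $1-o(1)$ the variety $A$ is ordinary, has irreducible characteristic polynomial and satisfies $\Aut(A)=\{\pm1\}$. As $\#\Aut(A)$ is bounded in terms of $g$, the measure $\BP_q$ is within $o(1)$ of the uniform measure in total variation.
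\end{remark}

\section{Local conditions at all primes}\label{se:proofs}

We first prove the sieve and then derive a general product formula, from which Theorems \ref{thm:cyclic}--\ref{thm:end} follow.

\subsection{Proof of Theorem \ref{thm:sieve}}
Let $\delta=1/(4n+4)$. By Proposition \ref{prop:cheb} and Lemma \ref{le:finite}(1), the primes $\ell\neq p$ in $(M,q^\delta]$ contribute a probability
\[
\ll_Z\sum_{M<\ell\leq q^\delta}\bigl(\ell^{-2}+\ell^nq^{-1/2}\bigr)\ll\frac1M+q^{-1/4}.
\]
Let $\varphi_q$ be the indicator function of the event that $\sigma_\ell(A)\in Z(\F_\ell)$ for some $\ell>q^\delta$ other than $p$. By Theorem \ref{thm:model}(1) and Theorem \ref{thm:matrixsieve}(2), the sum of $\varphi_q(A_F)$ over $\CM_q^*(\Omega)$ is $o(q^d)$. Theorem \ref{thm:model}(2) then gives $\limsup\BE_q\varphi_q\leq\ep$ for every $\ep>0$. \qed

\subsection{The product formula and cyclicity}
By Remark \ref{rem:uniform} we may ignore the non-ordinary $A$. Theorem \ref{thm:model} and Lemma \ref{le:admissible} give, for a fixed finite set $S$ and class functions $w_\ell:X_\ell(q)\to[0,1]$,
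\begin{equation}\label{eq:finite}
\BE_q\prod_{\ell\in S}w_\ell(\sigma_\ell(A))=\prod_{\ell\in S}\overline{w_\ell}+o(1).
\end{equation}

\begin{proposition}\label{prop:product}
For all $M\geq1$,
\begin{equation}\label{eq:tail}
\limsup_{q\to\infty}\ \BP_q\bigl(\sigma_\ell(A)\text{ is derogatory for some prime }\ell>M\bigr)\ll\frac1M.
\end{equation}
Consequently, let $w_\ell:X_\ell(q)\to[0,1]$ be class functions, possibly depending on $q$. Suppose that $w_\ell=1$ on the non-derogatory elements whenever $\ell$ exceeds a fixed bound. Then
\[
\BE_q\prod_\ell w_\ell(\sigma_\ell(A))=\prod_\ell\overline{w_\ell}+o(1).
\]
\end{proposition}

\begin{proof}
In \eqref{eq:tail}, the primes $\ell\neq p$ are covered by Theorem \ref{thm:sieve} for $Z_{\mathrm{der}}$. Consider $\ell=p$. The characteristic polynomial of a derogatory element of $\GL_g(\F_p)$ has discriminant zero, so such elements have density $O(1/p)$. If $p$ is constant and greater than $M$, it thus contributes $O(1/M)$ by \eqref{eq:finite}.

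Suppose that $p\to\infty$. Write $\det(x-F)=x^{2g}+b_1x^{2g-1}+\cdots$, and let $\Delta(F)$ be the discriminant of $x^g+b_1x^{g-1}+\dots+b_g$. By \eqref{eq:modp}, this last polynomial reduces modulo $p$ to the characteristic polynomial of $\sigma_p(F)$. For $p>g$, some element of $\GL_g(\F_p)$ has distinct eigenvalues, so $\Delta$ does not vanish on all of $\CM_q\bmod p$. By Theorems \ref{thm:matrixsieve}(1) and \ref{thm:model}, the prime $p$ contributes $o(1)$. This proves \eqref{eq:tail}.

For the second statement, truncate both products at a large $M$. The expectation changes by $O(1/M)+o(1)$, by \eqref{eq:tail}. The product of the means changes by $O(1/M)$, since $1-\overline{w_\ell}$ is $O(\ell^{-2})$ for large $\ell\neq p$ and is $O(1/p)$ for $\ell=p>M$. Now apply \eqref{eq:finite} and let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
Apply Proposition \ref{prop:product} to the indicator functions of the conditions $\dim\ker(\sigma-1)\leq1$. For the lower bound, note that $c_g(q)\geq c'_g(q)$. The factor of $c'_g(q)$ at $\ell$ is $1-O(\ell^{-2})$ for $\ell\neq p$ and $1-O(1/p)$ for $\ell=p$. It is also at least $1/\#X_\ell(q)$, by Lemma \ref{le:finite}(2) for $\ell\neq p$ and by taking a companion matrix for $\ell=p$. So $c'_g(q)\gg1$.
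\end{proof}

\subsection{Proof of Theorem \ref{thm:end}}
Let $A$ be ordinary with irreducible characteristic polynomial. Put $T=T_\iota(A)$, $R=\Z[\pi,q/\pi]$ and $E=\End_{\F_q}(A)$. By (D1), $E$ is the multiplier ring $\{z\in\Q(\pi):zT\subset T\}$. By Proposition \ref{prop:product} and Remark \ref{rem:uniform}, it suffices to show for each prime $\ell$ that $E\otimes\Z_\ell=R\otimes\Z_\ell$ if and only if $\sigma_\ell(A)$ is non-derogatory.

Let $O=\Z_\ell[z]$ be a monogenic order in an \'etale $\Q_\ell$-algebra, and let $L$ be a fractional ideal. The ring $O$ is Gorenstein, so $L$ has multiplier ring $O$ if and only if $L$ is invertible. As $O$ is semilocal, this means that $L$ is free. By Nakayama's lemma, that is equivalent to $z$ being non-derogatory on $L/\ell L$.

For $\ell\neq p$ we have $R\otimes\Z_\ell=\Z_\ell[\pi]$, and the claim follows from (D2). At $p$, the projection onto $T'$ is $\lim_k\pi^{k!}$, which lies in $R\otimes\Z_p$. So $R\otimes\Z_p$ and $E\otimes\Z_p$ both split into two factors according to $T'\oplus T''$. The Rosati involution preserves both rings and exchanges the factors, so it is enough to compare the factors acting on $T'$. As $\pi$ is invertible on $T'$, the factor of $R\otimes\Z_p$ is $\Z_p[\pi|_{T'}]$. The previous paragraph applies with $L=T'$. \qed

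\subsection{Proof of Theorem \ref{thm:curves}}
By the precise form of Torelli's theorem \cite{Ser}, the map $C\mapsto\Jac C$ is injective on $\F_q$-isomorphism classes. Moreover $\#\Aut(\Jac C)$ equals $\#\Aut(C)$ if $C$ is hyperelliptic, and $2\#\Aut(C)$ otherwise. By Remark \ref{rem:curves}, $\sum_C1/\#\Aut(C)\sim q^{3g-3}$, and $3g-3=d$ for $g\in\{2,3\}$.

\emph{Genus two.} It follows that the law of $\Jac C$ is within $o(1)$ of $\BP_q$ in total variation. So Theorem \ref{thm:cyclic} applies, and it remains to count the $\sigma\in X_\ell(q)$ that fix a plane pointwise.

If $\ell=p$, only the identity does. If $\ell\nmid q(q-1)$, a fixed plane is Lagrangian, and $\sigma$ acts by $q$ on a complementary Lagrangian. These $\sigma$ form one $G(\F_\ell)$-conjugacy class, with centraliser $\GL_2(\F_\ell)$. In both cases the density is $1/\#\GL_2(\F_\ell)=1/(\ell(\ell-1)(\ell^2-1))$.

Let $\ell\mid q-1$. There are $\ell^2(\ell^2+1)$ non-degenerate planes, each fixed pointwise by $\ell^3-\ell$ elements of $G(\F_\ell)$. There are $(\ell+1)(\ell^2+1)$ Lagrangian planes, each fixed pointwise by $\ell^3$ elements. This makes $\ell^7+\ell^6+\ell^5+\ell^4$ pairs. Each of the $\ell^4-1$ transvections is counted $\ell^2+\ell+1$ times, the identity is counted $(\ell^2+1)(\ell^2+\ell+1)$ times, and any other element at most once. Removing the repetitions leaves $\ell^7-\ell^3-\ell^2$ elements out of $\ell^4(\ell^2-1)(\ell^4-1)$. This gives the formula for $c_2(q)$.

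Now let $q$ be odd. The number of square-free binary sextic forms defining a given $C$ is proportional to $1/\#\Aut(C)$, and all but a proportion $O(1/q)$ of such forms have non-zero leading coefficient. This proves the assertion on sextics.

The group of substitutions $(x,y)\mapsto(u^2x+b,u^5y)$, of order $q(q-1)$, acts on the $q^5-q^4$ monic square-free quintics. Its orbits are the pairs consisting of a curve and a rational Weierstrass point, and its stabilisers are their automorphism groups. So a random quintic yields $C$ with probability $W(C)/(q^3\#\Aut(C))$, where $W(C)$ is the number of rational Weierstrass points. Now $W(C)$ is the number of fixed points of $\sigma_2(\Jac C)$, under the isomorphism $G(\F_2)\cong S_6$ given by the action on the six odd theta characteristics. We apply Proposition \ref{prop:product} with $w_2$ multiplied by $W/6$. The factor at $2$ becomes the proportion of elements of the point stabiliser $S_5$ with $\dim\ker(\sigma-1)\leq1$. For $\sigma\in S_5$ this dimension is the number of cycles minus one. The proportion is therefore $(24+50)/120=37/60$.

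\emph{Genus three.} The law of $\Jac C$ is at most $(2+o(1))\BP_q$. So $\Jac C$ is ordinary with probability $1-o(1)$, and \eqref{eq:tail} holds for Jacobians. When $p\to\infty$, a fixed finite set $S$ eventually omits $p$, and \eqref{eq:finite} holds for Jacobians by Remark \ref{rem:curves}. The truncation argument in Proposition \ref{prop:product} finishes the proof. \qed

\appendix
\section{The volume of the elliptic set}\label{se:volume}

We keep the notation $\CE$, $\tau$, $\CS$ and $\CR$ of \S\ref{se:model}. The following computation is a variant of Weyl's integration formula.

\begin{proposition}\label{prop:volume}
The set $\CR$ is open in $G(\R)$, and $\mu(\CR)=2^{g+1}$.
\end{proposition}

\begin{proof}
Let $U\cong\mathrm U(g)$ be a maximal compact subgroup, so that $\mathbb H_g=G(\R)/U$. Let $\mathfrak g=\mathfrak u\oplus\mathfrak p$ be the Cartan decomposition. Write $\mathrm d\mu=\mathrm d\tau\,\mathrm dk$, where $\mathrm dk$ is the Haar probability measure on $U$ and $\mathrm d\tau$ is an invariant measure on $\mathbb H_g$. Up to a null set, the preimage of $\CS$ in $G(\R)$ covers $\Gamma\backslash G(\R)$ twice, because $-1$ acts trivially on $\mathbb H_g$. Hence $\vol(\CS)=2$.

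Consider the map
\[
\beta:G(\R)\times^UU\longrightarrow G(\R),\qquad(h,k)\longmapsto hkh^{-1},
\]
where $U$ acts on itself by conjugation. Its source is the manifold of pairs $(\tau,x)$ with $x\tau=\tau$, and carries the measure $\mathrm d\tau\,\mathrm dk$. After left translation, the differential of $\beta$ at $(1,k)$ sends $(X,Y)\in\mathfrak p\oplus\mathfrak u$ to $(\Ad k^{-1}-1)X+Y$. By equivariance, the Jacobian at $(h,k)$ is
\[
j(k)=\bigl|\det(\Ad k^{-1}-1\mid\mathfrak p)\bigr|.
\]
The eigenvalues of $\Ad k$ on $\mathfrak p$ are $(z_az_b)^{\pm1}$ for $a\leq b$, where $z_1,\dots,z_g$ are the eigenvalues of $k\in\mathrm U(g)$. So $j(k)\neq0$ on $U\cap\CE$, which is open and of full measure in $U$. Elements of $\CE$ have a unique fixed point, so $\beta$ maps $G(\R)\times^U(U\cap\CE)$ diffeomorphically onto $\CE$. It follows that $\CR$ is open and
\[
\mu(\CR)=\vol(\CS)\int_Uj(k)\,\mathrm dk=2\int_Uj(k)\,\mathrm dk.
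\]

To evaluate the integral, repeat the computation for the compact form $G_c$ of $G$, with Haar probability measures. Its Lie algebra is $\mathfrak u\oplus i\mathfrak p$, so the Jacobian is again $j(k)$. Hence $\int_Uj(k)\,\mathrm dk$ is the mean number of fixed points of an element of $G_c$ on $G_c/U$. This space is the Grassmannian of Lagrangian subspaces of $\BC^{2g}$. Almost every element of $G_c$ has distinct eigenvalues, and then it preserves exactly $2^g$ Lagrangians. The integral is therefore $2^g$.
\end{proof}

\end{document}
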